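# Global and High-Accuracy Solution of the Celis–Dennis–Tapia Problem in Nearly Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Celis–Dennis–Tapia (CDT) problem asks for the minimum of a nonconvex quadratic function over the intersection of two ellipsoids in $\mathbb R^n$. The fastest published global method of high accuracy needs about $n^6$ arithmetic operations. We lower the exponent to any number above the matrix multiplication exponent $\omega$. More generally, for fixed $m$ and any $\theta>\max\{\omega,m\}$, a randomized algorithm solves a quadratic program with $m$ quadratic constraints, one of them a ball, to accuracy $\varepsilon$ in $n^\theta\,\mathrm{polylog}(n/\varepsilon)$ operations. No genericity assumption or constraint qualification is required. The algorithm is a recursive subspace framework. It covers all null vectors of a matrix depending on several parameters by subspaces of polylogarithmic dimension. The same framework globally minimizes the smallest eigenvalue of a symmetric matrix polynomial.

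**Key words.** CDT problem, quadratically constrained quadratic programming, subspace framework, global optimization, eigenvalue optimization, arithmetic complexity

**AMS subject classifications.** 90C20, 90C26, 65F15, 68Q25, 14P10

## 1. Introduction

This paper is about the cost of globally solving

$$
q_*:=\min\{q_0(w)\mid w\in\mathbb R^n,\ q_1(w)\le0,\dots,q_m(w)\le0\},\qquad 
q_i(w)=\begin{bmatrix}w\\1\end{bmatrix}^T\!A_i\begin{bmatrix}w\\1\end{bmatrix},
\tag{1.1}
$$

when $m$ is fixed. The $A_i$ are real symmetric matrices, scaled so that $\|A_i\|\le1$, and $q_1(w)=\|w\|^2-1$. The other functions need not be convex. An *$\varepsilon$-solution* is a vector $w$ with $q_0(w)\le q_*+\varepsilon$ and $q_i(w)\le\varepsilon$ for $i\ge1$. We require high accuracy: the cost may grow only polynomially in $\log(1/\varepsilon)$.

For $m=1$ this is the trust-region subproblem, which can be solved at the cost of a symmetric eigendecomposition. The case $m=2$ contains the CDT problem [9], which arises in trust-region methods for equality-constrained optimization. Here Lagrangian duality can fail, and the Hessian of the Lagrangian can be indefinite at every Karush–Kuhn–Tucker (KKT) point [8]. We ask whether the second constraint really makes the problem more expensive than dense linear algebra, and how the cost grows with further constraints.

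### 1.1. Literature

Barvinok [3] showed that a fixed number of homogeneous quadratic equations can be tested for a nonzero solution in polynomial time. Grigoriev and Pasechnik [15] obtained bounds of the form $n^{O(m)}$. Building on [3], Bienstock [6] proved that (1.1) is solvable in time polynomial in the input length and $\log(1/\varepsilon)$. These works leave the exponent unspecified.

For $m=2$, Sakaue, Nakatsukasa, Takeda and Iwata [25] find all multipliers from a two-parameter eigenvalue problem. Their method takes $O(n^6)$ operations, apart from a factor depending on the accuracy, in exact arithmetic that includes eigenvalue computations. This is the lowest exponent we know of in the literature. Consolini and Locatelli [12] give another polynomial bound of high degree in the real-number model.

For general $m$, a generic instance has $2^m\binom nm$ complex KKT points with all constraints active [21]. The symbolic method of Safey El Din and Schost [24] is roughly quadratic in this number. On generic instances its bit cost has exponent $2m+6$, which is $10$ for the CDT problem.

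Our starting point is Mengi's work on maximizing the distance to instability [20], which builds on [18]. It restricts a parameter-dependent matrix to a subspace and uses two properties. *Monotonicity* says that restriction can only raise a minimum over vectors. *Interpolation* says that nothing is lost when the subspace contains the minimizing vector. Together they give global convergence of a greedy method when one *maximizes* over the parameters.

For a minimization problem such as (1.1), these properties alone do not prevent a greedy subspace from missing the global optimum. We therefore construct many small subspaces which jointly interpolate at *every* parameter value.

Several other ideas are borrowed.

- The recursion is modeled on cuttings of hyperplane arrangements [10].
- Section 2 is an approximate parametrization in the tradition of Yomdin and Gromov [26, 16], related to doubling coverings [14]. Binyamini and Novikov [7] bound the number of charts by a polynomial in the degree. We need the exponent of the degree to equal the dimension.
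- Lemma 4.2 adapts Demailly's approximation argument [13].
- The determinant potential in Lemma 4.1 is familiar from ellipsoidal rounding [19].
- Lemma 4.4 uses ranks of residues, as in contour eigensolvers [5], and Gaussian regularization of resolvents, as in [2].

### 1.2. Outline and Contributions

The main result, Theorem 5.2, computes an $\varepsilon$-solution of (1.1) in

$$
O\big(n^\theta\log^C(2n/\varepsilon)\big)\ \text{operations, for any fixed }\theta>\max\{\omega,m\}.
$$

For the CDT problem the exponent falls from $6$ to $3$ with classical matrix multiplication, and to $2.372$ with [1]. A recent preprint [23] states $\omega\le9/4$, which would lower it further. For $m\ge3$, the cost is almost linear in the generic number of KKT points.

Section 2 proves a covering theorem for scalar rational functions. Section 3 introduces the subspace framework and its monotonicity and interpolation properties. Section 4 shows that, with $d$ parameters, one step replaces a problem of order $k$ by about $K^d$ problems of order about $k/K$. This yields the subspace cover of Theorem 4.5. Section 5 applies the cover to (1.1) and to eigenvalue minimization.

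We count operations in exact real arithmetic. Comparisons, square roots, $\exp$, $\log$, and uniform or Gaussian samples have unit cost. The real roots of a univariate polynomial are available at a cost polynomial in its degree, and we use this only for polylogarithmic degrees. For $\theta>\omega$, block recursion gives the Cholesky factor, inverse and determinant of a positive definite matrix of order $k$ in $O(k^\theta)$ operations.

Throughout, $\|\cdot\|$ is the Euclidean or spectral norm and $|\cdot|$ is the maximum norm. We write $\Delta_s=\{z\in\mathbb C^d:|z|\le s\}$ and $Q_s=\Delta_s\cap\mathbb R^d$. The letter $c$ denotes constants depending **only on $d$**. The letter $C$ denotes constants that may depend on all fixed parameters.

## 2. Covering by Polynomial Charts

A list $u$ of continuous functions on a set $Z$ is *proper* if $\{x\in Z:|u(x)|\le B\}$ is compact for every $B$. The important feature of the next result is the factor $D^d$. We obtain it by centering each chart at a nondegenerate solution of $d$ polynomial equations.

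**Theorem 2.1 (Covering).** *Fix $d\ge1$ and $\eta\in(0,1/2]$. Let $u=(u_1,\dots,u_s)$ be a list of real rational functions that contains the coordinates $x_1,\dots,x_d$. Suppose that their common denominator $H$ and their numerators have degree at most $D$, and that $u$ is proper on $Z=\{x\in\mathbb R^d:H(x)\ne0\}$. Let $r\ge2$, $0<\delta\le1/4$ and $\Lambda=sr\log(1/\delta)$.*

*A randomized algorithm, of cost polynomial in $D$ and $\Lambda$, returns at most $CD^d\Lambda^c$ real polynomial maps $\Phi$ with the following properties.*

**(i)** *$\Phi_i(t)-\rho_it_i$ depends only on $t_1,\dots,t_{i-1}$, for some $\rho_i\ge\delta$. The map $\Phi$ has degree less than $r$ in each variable, and coefficients of modulus at most $2^d$.*

**(ii)** *$\Phi(0)\in Z$, and the Taylor coefficients at $0$ of total order less than $r$ of every $u_i\circ\Phi$ have modulus at most $2^d$.*

**(iii)** *There is a set $\mathcal E$ of expected measure at most $\delta CD^d\Lambda^c$ such that every $x\in(Q_1\cap Z)\setminus\mathcal E$ with $|u(x)|\le1$ is within $4^d2^{-r}$ of one of the sets $\Phi(Q_\eta)$, in the maximum norm.*

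*Proof.* **Strata.** A *$j$-stratum* consists of a real set
$$Z=\{P_{j+1}=\dots=P_d=0,\ H\neq0\}$$
and a proper list $u$ on $Z$ of rational functions with denominator $H$. The list must contain the coordinates, and the Jacobian $\partial(P_{j+1},\dots,P_d)/\partial(x_{j+1},\dots,x_d)$ must be nonsingular on $Z$. Put $B=2^{d-j}$, and call $y\in Z$ *admissible* if $|u(y)|\le B$. The input is a $d$-stratum.

Consider a $j$-stratum with $j\ge1$. Fixing $x_1,\dots,x_{j-1}$ gives a *fiber*, which is a smooth curve with local parameter $x_j$. Let $\mathcal D$ be differentiation with respect to $x_j$ along the fibers. By Cramer's rule, $\mathcal D$ is a rational vector field without poles on $Z$. Write $u_{i,l}=\mathcal D^lu_i/l!$.

Let $\Sigma=\{\delta,2\delta,4\delta,\dots\}$, ending with the first element larger than $2B$. Fix an odd integer $\kappa\ge4/\eta$, draw $\beta$ uniformly from $[B,2B]$, and set

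$$
\mathcal T=\{i\beta/\kappa: i\text{ odd},\ |i|\le\kappa\},\qquad
\mathcal F=\{\sigma^lu_{i,l}:\sigma\in\Sigma,\ 0\le l\le r,\ \text{all }i\}.
$$

For each $\rho\in\Sigma$, $v\in\mathcal F$ with $\mathcal Dv\not\equiv0$, and $\tau\in\mathcal T$, form the child

$$
Z'=\{y\in Z:v(y)=\tau,\ \mathcal Dv(y)\ne0\},\qquad
u'=\big((\rho^lu_{i,l})_{i,\ 0\le l<r},\ \delta/\mathcal Dv\big).
$$

This is a $(j-1)$-stratum. Its new equation is the numerator of $v-\tau$, and the enlarged Jacobian is nonsingular because $\mathcal Dv\ne0$. The list $u'$ is proper because it contains $u$ and $\delta/\mathcal Dv$.

Passing to a child multiplies the degrees and the length of the list by $O(r)$. Hence there are at most $C\Lambda^c$ strata in all, each of degree at most $Cr^dD$. By Bézout's bound for nondegenerate solutions, there is $M\le CD^d\Lambda^c$ such that:

- every $0$-stratum has at most $M$ points;
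- on any fiber, each $v\in\mathcal F$ takes each value at no more than $M$ points where $\mathcal Dv\ne0$.

**Bad points.** Call an admissible point $y$ of a $j$-stratum, $j\ge1$, *bad* if one of the following holds.

(a) $\delta^l|u_{i,l}(y)|>B$ for some $i$ and some $l\le r$.

(b) The fiber of $y$ contains a point with $|x_j|\le2B$ at which some $v\in\mathcal F$ satisfies $v\in\mathcal T$ and $|\mathcal Dv|<\delta$.

In case (a), take $l$ minimal for the given $i$. Then $l\ge1$, and $v=\delta^{l-1}u_{i,l-1}$ satisfies $|v|\le B$ and $|\mathcal Dv|>B/\delta$ at $y$. By change of variables, the part of a fiber where these two inequalities hold has $x_j$-length at most $(\delta/B)\,2BM=2\delta M$.

For (b), the part of a fiber with $|x_j|\le2B$ has $x_j$-length at most $4BM$. The values that $v$ takes there at points with $|\mathcal Dv|<\delta$ therefore form a set of measure at most $4BM\delta$. Every element of $\mathcal T$ has probability density at most $\kappa/B$. So (b) holds for a given fiber with probability at most $\delta CM\Lambda^c$.

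Let $\mathcal E$ consist of those $x\in Q_1$ that share their first $j$ coordinates with a bad point of some $j$-stratum. Fubini's theorem gives the measure bound in (iii).

**One step.** Let $y$ be admissible and not bad. We claim that some child has an admissible point $y'$, with the same first $j-1$ coordinates as $y$, such that

$$
\Big|u_i(y)-\sum_{l<r}\rho^lu_{i,l}(y')\,t^l\Big|\le2^{d-r}\quad\text{for all }i
\tag{2.1}
$$

for some $t\in[-\eta,0]$.

Let $\sigma\in\Sigma$ be smallest such that $\sigma^l|u_{i,l}(y)|>\beta$ for some $i$ and some $l\le r$. It exists because $x_j$ is in the list, and $\sigma>\delta$ because (a) fails. Put $\rho=\sigma/2$. Fix such an $i$ and take $l$ minimal, so that $l\ge1$.

Follow the flow of $\mathcal D$ from $y$ until the first time $t_*\ge0$ at which a function in $\mathcal F$ takes a value in $\mathcal T$. Since $\pm\beta\in\mathcal T$, up to this time we have
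$$\rho^{l'}|u_{i',l'}|\le\beta\quad\text{for all }i'\text{ and }l'\le r,\qquad \sigma^l|u_{i,l}|\ge\beta.$$
In particular $u$ stays bounded, so by properness the trajectory stays in a compact subset of $Z$. The function $\sigma^{l-1}u_{i,l-1}$ starts in $[-\beta,\beta]$ and moves monotonically with speed at least $\beta/\sigma$. The spacing of $\mathcal T$ is $2\beta/\kappa$. Hence $t_*\le2\sigma/\kappa\le\eta\rho$.

At the endpoint $y'$ we have $v(y')=\tau$ for some $v\in\mathcal F$ and $\tau\in\mathcal T$. Also $|\mathcal Dv(y')|\ge\delta$, because (b) fails. So $y'$ is admissible in the child $(\rho,v,\tau)$. Taylor's formula at $y'$, with $t=-t_*/\rho$, has remainder at most $\beta\eta^r\le2^{d-r}$. This proves (2.1).

**Charts.** Let $a$ be an admissible point of a $0$-stratum, and let $\rho_j,\mathcal D_j$ be the scales and vector fields along its ancestry. Near $t=0$, compose the flows:

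$$
\Psi(t)=e^{t_d\rho_d\mathcal D_d}\circ\dots\circ e^{t_1\rho_1\mathcal D_1}(a).
$$

For an original function $u_i$, the coefficient of $t^\alpha$ in $u_i\circ\Psi$ is
$$\frac{\rho^\alpha}{\alpha!}\,\mathcal D_1^{\alpha_1}\cdots\mathcal D_d^{\alpha_d}u_i(a).$$
If all $\alpha_j<r$, this is an entry of the final list, so its modulus is at most $2^d$.

Let $\Phi$ be the Taylor series of $\Psi$ truncated to these $\alpha$. The flow of $\mathcal D_j$ fixes $x_1,\dots,x_{j-1}$ and translates $x_j$, which gives (i). Since $\Phi-\Psi=O(|t|^r)$, we also get (ii).

Starting from a point $x$ as in (iii), the one-step construction never meets a bad point. Substitute the $d$ expansions (2.1) into one another. As $\sum_l\eta^l\le2$, the total error is at most $2^d2^{d-r}$. Applied to the coordinate functions, this proves (iii).

Finally, the points of the $0$-strata are computed in polynomial time by real algebraic algorithms in the fixed dimension $d$ [4]. ∎

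We record a consequence of (i):

$$
\Phi\text{ is injective on }\mathbb C^d,\qquad|\det\Phi'|\ge\delta^d,\qquad\Phi(\Delta_{1/2})\subset\Delta_{4^d}.
\tag{2.2}
$$

## 3. A Recursive Subspace Framework

Fix $d$ and $\theta>\max\{\omega,d\}$. The framework uses a fixed integer $J$ and a large even integer $L$, both chosen in Section 4.3. The other parameters are

$$
R_j=4^d8^j,\qquad R=R_{J+1},\qquad s_j=16^{-j}/2,\qquad\eta=s_J/R,
$$
$$
\mu=e^{-L},\qquad K=L^J,\qquad D=2L^{J+1},\qquad\delta=\mu^{d+1},\qquad r=L^4.
$$

We assume that $L$ exceeds a sufficiently large constant and that all matrix orders $k$ satisfy $6k\le e^L$. A constant factor depending on $J$ can then be absorbed by one more power of $L$. This is why the exponents $c$ below do not depend on $J$.

The input is a real symmetric $k\times k$ matrix polynomial $F$ in $d$ variables such that

$$
\begin{aligned}
&\|F(z)\|\le1/2&&\text{for }z\in\Delta_R,\\
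&F(x)\succeq0,\text{ with at most }\nu\text{ eigenvalues less than }\gamma,&&\text{for }x\in Q_R.
\end{aligned}
\tag{3.1}
$$

Here $\nu$ is fixed and $0<\gamma<1$. We seek subspaces that approximately contain the null vectors of $F(x)$ for all $x\in Q_1$.

The first task is to divide $Q_1$ into charts adapted to

$$
\varphi(x)=\tfrac1k\log\det(F(x)+\mu I)\in[-L,0].
$$

The degree of this determinant is too high for Theorem 2.1. We replace it by polynomials of degree $D$, fitted greedily.

For a polynomial $p$, put $\|p\|_{a,s}^2=\sum_\alpha|\partial^\alpha p(a)/\alpha!|^2s^{2(\alpha_1+\dots+\alpha_d)}$. Parseval's identity and the Cauchy–Schwarz inequality give

$$
C^{-1}\max_{a+\Delta_{s/2}}|p|\ \le\ \|p\|_{a,s}\ \le\ \max_{a+\Delta_s}|p|.
\tag{3.2}
$$

Given a finite set $S\subset Q_{R_0}$, define Hilbert norms on the polynomials of total degree at most $D$ by

$$
\|p\|_j^2=\|p\|_{0,R_j}^2+\sum_{a\in S}e^{-2L^j\varphi(a)}\|p\|_{a,\mu^3R_j}^2,\qquad j=1,\dots,J.
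$$

Let $\mathbf p_j$ be a vector of real polynomials forming an orthonormal basis for the $j$th norm. The function

$$
b_j(z)=\log\|\mathbf p_j(z)\|=\log\max\{|p(z)|:\|p\|_j\le1\},
$$

where $p$ may have complex coefficients, is finite and plurisubharmonic on $\mathbb C^d$.

Let $\Gamma_p=\{\cos(i\pi/p):0\le i\le p\}$. Interpolation on $\Gamma_p$ has Lebesgue constant at most $p$ for $p\ge2$. The grid $\Gamma=(\Gamma_{L^3})^d$ contains $(\Gamma_{L^2})^d$ and the origin.

> **Algorithm 1: Greedy Selection of Charts**
>
> 1. Set $S=\emptyset$.
> 2. For $j=1,\dots,J$, compute $\mathbf p_j$, draw a real standard Gaussian vector $\xi_j$, and set $g_j=\xi_j^T\mathbf p_j$.
> 3. Apply Theorem 2.1 to the list $u$ consisting of all the functions $x_i$, $\ \delta\,\partial_ig_j/g_j$ and $\delta^2\,\mathbf p_j^T\mathbf p_j/g_j^2$.
> 4. The *test points* are the points $a=\Phi(\eta t)$, for all returned charts $\Phi$ and all $t\in\Gamma$. If some test point satisfies $b_j(a)>L^j\varphi(a)$ for some $j$, add one such point to $S$ and go to step 2. Otherwise return the charts.

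The list in step 3 is proper because $\mathbf p_j$ never vanishes. Its degree is $O(KL)$, so each round produces at most $L^cK^d$ charts. On termination,

$$
b_j(a)\le L^j\varphi(a)\quad\text{for all test points }a\text{ and }j=1,\dots,J.
\tag{3.3}
$$

The second task is to attach a subspace to each chart. Put
$$F_\Phi(t)=F(\Phi(\eta t)),\qquad N(t)=(F_\Phi(t)+\mu I)^{-1}.$$
Let $P$ be the tensor-product polynomial interpolant of $N$ on $(\Gamma_{L^2})^d$. Define the residual $T$ and the block row $Y$ by

$$
T(t)=I-P(t)(F_\Phi(t)+\mu I),\qquad Y=\big[\,T(t)\ \ \ \mu N(t)\,\big]_{t\in\Gamma}.
$$

> **Algorithm 2: The Recursive Subspace Framework**
>
> 1. If the order $k$ of $F$ is at most $K$, declare a leaf and stop.
> 2. Run Algorithm 1, and set $\ell=\lfloor L^ck/K\rfloor$, with $c$ as fixed in Section 4.3.
> 3. For each chart $\Phi$, form $Y$ and draw a standard Gaussian matrix $\Omega$ with $2\ell$ columns. Compute a matrix $V$ whose columns are an orthonormal basis for the range of $Y\Omega$, and recurse on $V^TF_\Phi V$.

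The matrix $Y$ has full row rank, and our parameters will give $2\ell\le k/2$. Thus $Y\Omega$ has full column rank almost surely, and $V$ is obtained from a Cholesky factorization. A leaf represents the range of the product $U$ of the matrices $V$ on its path from the root.

### 3.1. Theoretical Properties of the Framework

The next two results are our counterparts of the two basic properties in [20].

**Theorem 3.1 (Monotonicity).** *If $F$ satisfies (3.1), then so does $V^TF_\Phi V$, with the same $\nu$ and $\gamma$.*

*Proof.* By (2.2), the map $t\mapsto\Phi(\eta t)$ sends $\Delta_R$ into $\Delta_{R_0}$ and $Q_R$ into $Q_{R_0}$. Compression by $V$ does not increase the norm. By the Courant–Fischer theorem, it does not decrease the $i$th smallest eigenvalue. ∎

Let $I_i$ denote interpolation in the $i$th variable. We shall use twice the identity

$$
f-I_1\cdots I_df=\sum_{i=1}^dI_1\cdots I_{i-1}(f-I_if).
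\tag{3.4}
$$

**Theorem 3.2 (Interpolation).** *Let $W=I-VV^T$. For every $t\in Q_1$ and every $v$ with $\|v\|\le1$,*

$$
\|Wv\|\le\mu+L^{3d}\,\|WY\|\,\big(2+\|F_\Phi(t)v\|/\mu\big).
$$

*Proof.* The polynomial $P$ has degree at most $L^2$ in each variable, and norm at most $L^{2d}/\mu$ on $Q_1$. Bernstein's growth inequality gives $\|P\|,\|T\|\le e^{CL^2}$ on $\Delta_8$.

By Hermite's contour formula, the error on $[-1,1]$ of interpolating a polynomial $f$ on $\Gamma_p$ is at most $3^{-p}\max_{|\zeta|=8}\|f(\zeta)\|$. Taking $p=L^3$ and using (3.4), we find that $T$ is within $\mu$ of its interpolant on $\Gamma$ throughout $Q_1$. Hence

$$
\|WT(t)\|\le\mu+L^{3d}\|WY\|,\qquad\|WP(t)\|\le L^{2d}\|WY\|/\mu.
$$

Now apply $W$ to the identity $v=T(t)v+P(t)(F_\Phi(t)v+\mu v)$. ∎

## 4. Complexity Analysis of the Subspace Framework

By Theorem 3.2, the subspace captures all null vectors on its chart once $\|WY\|$ is small. The main work is therefore to show that $Y$ is close to a matrix of rank $\ell$.

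### 4.1. The Greedy Phase

**Lemma 4.1 (Termination).** *Algorithm 1 stops after at most $L^C$ rounds. With probability at least $1-L^C\mu$, its last round has the following properties.*

**(i)** *$\|\xi_j\|\le e^L$, and hence $\log|g_j|\le b_j+L$, for every $j$.*

**(ii)** *$\int_{\Delta_{R_0}}(e^{b_j}/|g_j|)^{1/2}\le e^L$ for every $j$.*

**(iii)** *Every point of $Q_1$ is within $2\mu$ of some $\Phi(Q_\eta)$.*

*Proof.* Represent $\|\cdot\|_j^2$ by its Gram matrix in a basis orthonormal for $\|\cdot\|_{0,R_j}$. Adding $a$ to $S$ increases the quadratic form by at least $e^{-2L^j\varphi(a)}|p(a)|^2$. It therefore multiplies the determinant by at least $1+e^{2b_j(a)-2L^j\varphi(a)}$. Thus each added point at least doubles the product of the $J$ determinants.

By (3.2) and $\varphi\ge-L$, all eigenvalues of the Gram matrices are at most $1+C|S|e^D$. Consequently
$$2^{|S|}\le(1+C|S|e^D)^{J(D+1)^d},$$
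which forces $|S|\le L^C$.

It now suffices to bound the failure probability of one round, conditioned on the preceding ones. Part (i) follows from Markov's inequality.

For each $z$, the real or the imaginary part of $g_j(z)$ is a Gaussian of variance at least $e^{2b_j(z)}/2$. The integrand in (ii) therefore has bounded expectation, and Markov's inequality applies again.

For (iii), consider a line parallel to the $i$th axis. On it, $|\partial_ig_j/g_j|>1/\delta$ is possible only within distance $D\delta$ of one of the at most $D$ complex roots of $g_j$. Also, at a fixed real point, $|g_j|<\delta e^{b_j}$ has probability at most $\delta$. So the set of points of $Q_1$ not covered by Theorem 2.1(iii) has expected measure at most $\delta L^C$.

With probability at least $1-L^C\mu$, this set has measure less than $\mu^d$. Then every point of $Q_1$ is within $\mu$ of a covered point. Since $4^d2^{-r}\le\mu$, part (iii) follows. ∎

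We use the Ohsawa–Takegoshi theorem in its one-point form [22, 13]. *Let $\Omega\subset\mathbb C^d$ be a bounded pseudoconvex domain, let $\psi$ be plurisubharmonic on $\Omega$, and let $z\in\Omega$ satisfy $\psi(z)>-\infty$. Then there is a holomorphic $f$ on $\Omega$ with $f(z)=e^{\psi(z)}$ and $\int_\Omega|f|^2e^{-2\psi}\le C$, where $C$ depends only on $d$ and the diameter of $\Omega$.*

**Lemma 4.2 (Domination).** *Put $b_0=0$. For every complex matrix $E$ with $\|E\|\le\mu^3$, the following hold on $\Delta_{R_0}$:*

$$
\frac{L^j}{k}\log|\det(F+\mu I+E)|\le b_j+CL\qquad(1\le j\le J),
\tag{4.1}
$$
$$
b_{j+1}\le Lb_j+CL^2\qquad(0\le j<J).
\tag{4.2}
$$

*Proof.* Fix $j\ge1$. We first show that a plurisubharmonic function $\psi$ with

$$
\psi\le0\text{ on }\Delta_{4R_j},\qquad\psi\le L^j\varphi(a)\text{ on }a+\Delta_{4\mu^3R_j}\text{ for all }a\in S,
\tag{4.3}
$$

satisfies $\psi\le b_j+CL$ on $\Delta_{R_0}$.

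Let $z\in\Delta_{R_0}$. The constant polynomial shows that $b_j(z)\ge-L^{j+1}-CL$, so we may assume $\psi(z)\ge-L^{j+1}$. Take $f$ from the Ohsawa–Takegoshi theorem on the interior of $\Delta_{4R_j}$. By (4.3) and the mean value inequality,

$$
|f|\le C\text{ on }\Delta_{2R_j},\qquad|f|\le C\mu^{-3d}e^{L^j\varphi(a)}\text{ on }a+\Delta_{\mu^3R_j}\quad(a\in S).
$$

Let $p$ be the Taylor polynomial of $f$ at $0$ of total degree $D$. On $\Delta_{R_j}$ we have
$$|f-p|\le C2^{-D}\le\tfrac12e^{-L^{j+1}}.$$
Hence $|p(z)|\ge e^{\psi(z)}/2$. Moreover, (3.2) and $\varphi\ge-L$ give $\|p\|_j^2\le C(1+|S|\mu^{-6d})\le e^{CL}$. The claim follows from $|p(z)|\le e^{b_j(z)}\|p\|_j$.

For (4.1), take $\psi$ to be its left-hand side minus $1$. The first condition in (4.3) follows from (3.1). On $a+\Delta_{4\mu^3R_j}$, Cauchy's estimate gives
$$F(z)+\mu I+E=(F(a)+\mu I)(I+X),\qquad\|X\|\le C\mu^2.$$
The second condition follows because $CL^j\mu^2\le1$.

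For (4.2), note that $4R_j=R_{j+1}/2$. By (3.2), we have $b_{j+1}\le C$ on $\Delta_{4R_j}$, and $b_{j+1}\le L^{j+1}\varphi(a)+C$ on $a+\Delta_{4\mu^3R_j}$. This settles $j=0$. For $j\ge1$, take $\psi=(b_{j+1}-C)/L$. ∎

### 4.2. Dimensions of the Subspaces

In this subsection we assume (i) and (ii) of Lemma 4.1, and $\Phi$ is any returned chart.

Theorem 2.1 controls only Taylor coefficients of order less than $L^4$, whereas $g_J$ may have much higher degree. The intermediate polynomials $g_1,\dots,g_{J-1}$ bridge this gap, one factor of $L$ at a time.

**Lemma 4.3 (Absence of Zeros).** *Let $G_0=1$ and $G_j=g_j\circ\Phi$. For $0\le j\le J$, the function $G_j$ has no zeros on $\Delta_{s_j}$, and*

$$
b_j\circ\Phi\le\log|G_j|+CL\quad\text{on }\Delta_{s_j}.
\tag{4.4}
$$

*Proof.* The case $j=0$ is trivial. Assume the statement for some $j<J$. Then $h=G_{j+1}/G_j^L$ is holomorphic on $\Delta_{s_j}$. By Lemma 4.1(i), (4.2) and (4.4),

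$$
|h|\le e^{CL^2}\quad\text{on }\Delta_{s_j}.
\tag{4.5}
$$

The center $a=\Phi(0)$ is a test point. Theorem 2.1(ii) gives $\delta^2e^{2b_{j+1}(a)}\le2^dg_{j+1}(a)^2$. Together with (4.1) for $E=0$, this yields
$$\log|G_{j+1}(0)|\ge L^{j+1}\varphi(a)-CL.$$
On the other hand, $\log|G_j(0)|\le L^j\varphi(a)+L$. This follows from (3.3) if $j\ge1$, and from $\varphi\ge-L$ if $j=0$. Therefore

$$
|h(0)|\ge e^{-CL^2}.
\tag{4.6}
$$

Near $0$, the chain rule gives

$$
\frac{\partial_ih}{h}=\sum_{l=1}^d\Big[\Big(\frac{\partial_lg_{j+1}}{g_{j+1}}-L\frac{\partial_lg_j}{g_j}\Big)\circ\Phi\Big]\,\partial_i\Phi_l,
$$

where $g_0=1$. Replace each bracket by its Taylor polynomial of total degree less than $r$, and call the resulting polynomial $\chi_i$. By Theorem 2.1(i) and (ii), $|\chi_i|\le A:=e^{CL}$ on $\Delta_{1/2}$.

The function $\partial_ih-\chi_ih$ vanishes to order $r$ at $0$. By (4.5) and Cauchy's estimate, it is bounded by $e^{CL^2}$ on $\Delta_{s_j/2}$. The Schwarz lemma on lines through $0$ gives

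$$
|\partial_ih-\chi_ih|\le\epsilon_*:=2^{-r}e^{CL^2}\quad\text{on }\Delta_{s_j/4}.
$$

Suppose that $h(t_0)=0$ for some $t_0\in\Delta_{s_j/8}$. The function $y(\zeta)=h((1-\zeta)t_0)$ is holomorphic and bounded by $e^{CL^2}$ for $|\zeta|\le2$. It satisfies $y(0)=0$, and $|y'|\le d(A|y|+\epsilon_*)$ for $|\zeta|\le1$. Integrating along radii shows that $|y|\le\epsilon_*$ for $|\zeta|\le1/(2dA)$.

Hadamard's three-circles theorem, with radii $1/(2dA)$, $1$ and $2$, now gives

$$
\log|h(0)|=\log|y(1)|\le CL^2-\frac{r(\log2)^2}{\log(4dA)}\le CL^2-\frac{L^3}{C}.
$$

For large $L$ this contradicts (4.6). Hence $G_{j+1}$ has no zeros on $\Delta_{s_j/8}=\Delta_{2s_{j+1}}$.

On this polydisc, the function $(e^{b_{j+1}\circ\Phi}/|G_{j+1}|)^{1/2}$ is therefore plurisubharmonic. Its integral is at most $\delta^{-2d}e^L$, by (2.2) and Lemma 4.1(ii). The mean value inequality bounds it by $e^{CL}$ on $\Delta_{s_{j+1}}$. This is (4.4) for $j+1$. ∎

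**Lemma 4.4 (Low Rank).** *The matrix $Y$ is within $L^c\mu/\gamma$, in the spectral norm, of a matrix of rank at most $L^ck/K$.*

*Proof.* Here $I_i$ denotes interpolation on $\Gamma_{L^2}$. We first prove that, for every $t\in\Gamma$ and every $i$,

$$
(N-I_iN)(t)\text{ is within }CL^2\mu^3\text{ of a matrix of rank at most }CLk/K.
\tag{4.7}
$$

We may assume $t_i\notin\Gamma_{L^2}$, since otherwise this matrix is zero. Let $t(\zeta)$ be $t$ with its $i$th coordinate replaced by $\zeta$, and set
$$M(\zeta)=F_\Phi(t(\zeta))+\mu I+E.$$
The perturbation $E$ is used only in this proof.

*Choice of $E$.* Let $\mu^{-6}E$ have independent standard complex Gaussian entries. For fixed $\zeta$, the norm of $M(\zeta)^{-1}$ is at most the sum, over the columns of $M(\zeta)$, of the reciprocal distance from that column to the span of the others. Each distance is less than $\mu^6s$ with probability at most $s^2$. Thus $\mathbb E\|M(\zeta)^{-1}\|\le2k\mu^{-6}$. Also $\mathbb E\|E\|\le k\mu^6$.

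By Markov's inequality and $6k\le1/\mu$, we can fix $E$ with $\|E\|\le\mu^5$ such that the mean of $\|M^{-1}\|$ over $|\zeta|=8$ is at most $\mu^{-7}$. In particular, $M^{-1}$ has no poles on that circle. It has none on $[-1,1]$ either, and there it differs from $N(t(\zeta))$ by at most $2\mu^3$.

*Counting poles.* Consider

$$
\psi(\zeta)=\log|\det M(\zeta)|-\frac kK\log|G_J(\eta\,t(\zeta))|,\qquad|\zeta|\le R.
$$

By Lemma 4.3, the second term is harmonic. By (4.1) and (4.4), $\psi\le CLk/K$.

At the test point $a=\Phi(\eta t)$ we have $\log|\det M(t_i)|\ge k\varphi(a)-2k\mu^4$. By (3.3) and Lemma 4.1(i), we also have $\log|g_J(a)|\le K\varphi(a)+L$. Hence $\psi(t_i)\ge-2Lk/K$.

Apply Jensen's formula with the discs of radii $9$ and $18$ about $t_i$. It shows that $\det M$ has at most $CLk/K$ zeros in $|\zeta|\le8$, counted with multiplicity.

*Residues.* Let $\varpi$ be the node polynomial of $\Gamma_{L^2}$. The integral

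$$
\frac1{2\pi\mathrm i}\oint_{|\zeta|=8}\frac{\varpi(t_i)}{\varpi(\zeta)(\zeta-t_i)}\,M(\zeta)^{-1}\,d\zeta
$$

has norm at most $3^{-L^2}\mu^{-7}\le\mu^3$. The residues at $t_i$ and at the nodes add up to the interpolation error of $M^{-1}$ at $t_i$.

At a zero $\zeta_0$ of $\det M$, the residue has rank at most the multiplicity of the zero. Indeed, the local Smith form writes the integrand as
$$\sum_l(\zeta-\zeta_0)^{-m_l}v_l(\zeta)w_l(\zeta)^T,$$
where the vectors $v_l,w_l$ are holomorphic and $\sum_lm_l$ is the multiplicity. The residue of the $l$th term is a sum of $m_l$ matrices of rank at most one.

The residues at all the zeros therefore have total rank at most $CLk/K$. Replacing $M^{-1}$ by $N$ changes the interpolation error by at most $CL^2\mu^3$. This proves (4.7).

*Conclusion.* For $t\in\Gamma$, identity (3.4) writes $(N-P)(t)$ as a combination of at most $L^c$ matrices of the form (4.7), with coefficients at most $L^c$. Here we use $\Gamma_{L^2}\subset\Gamma_{L^3}$. It follows that $T(t)=(N-P)(t)(F_\Phi(t)+\mu I)$ is within $\mu$ of a matrix of rank at most $L^ck/K$.

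By (3.1), $\mu N(t)$ is within $\mu/\gamma$ of a matrix of rank at most $\nu$. Since $Y$ has at most $L^c$ blocks and $k>K$, the lemma follows after enlarging $c$. ∎

### 4.3. Accuracy and Total Cost

Fix $c\ge3d$ so that Lemma 4.4 holds and Algorithm 1 returns at most $L^cK^d$ charts. Then fix $J$ with

$$
J(\theta-d)>c(\theta+1).
\tag{4.8}
$$

In particular $J>c$. For an input of order $n$ and a tolerance $\varepsilon\in(0,1/2)$, let $L$ be the least even integer above $C_0\log(2n)\log(2n/(\gamma\varepsilon))$, where $C_0$ is a sufficiently large constant.

**Theorem 4.5 (Subspace Cover).** *Let $F$ be an $n\times n$ real symmetric matrix polynomial of fixed degree in $d$ variables that satisfies (3.1), and let $\theta>\max\{\omega,d\}$.*

**(i)** *Algorithm 2 uses $O(n^\theta L^C)$ operations and produces at most $2n^\theta$ subspaces, each of dimension at most $L^J$.*

**(ii)** *With probability at least $1-\varepsilon$, every unit vector $v$ such that $F(x)v=0$ for some $x\in Q_1$ is within $\varepsilon$ of one of these subspaces.*

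**(iii)** *Given a fixed number of matrices $A$ and vectors $e$, the compressions $U^TAU$ and $U^Te$ for all leaves can be computed within the same cost. So can a product $Uz$ for any one leaf.*

*Proof.* A node of order $k$ has at most $L^cK^d$ children, each of order $2\ell\le2L^ck/K\le k/2$. By (4.8), the $\theta$th powers of their orders add up to at most

$$
L^cK^d(2L^c/K)^\theta k^\theta\le k^\theta/2.
$$

So the depth is at most $\log_2n$, and the sum of $k^\theta$ over all nodes is at most $2n^\theta$.

At each node we store the compressions of the coefficients of the original $F$, and of the data in (iii). To evaluate the node's matrix function, we compose the charts on its path and form a linear combination of the stored matrices. By Lemma 4.1, a node requires $L^C$ matrix operations of order $k$ and $L^C$ further scalar operations. This proves (i) and (iii).

For (ii), we use the following consequence of [17, Theorem 10.5]. If $\ell\ge2$, $2\ell\le k$, and $\Omega$ is Gaussian with $2\ell$ columns, then
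$$\mathbb E\|WY\|_F\le2\Big(\sum_{i>\ell}\sigma_i(Y)^2\Big)^{1/2}.$$
At an internal node, $L^c\le K<n$. So by Lemma 4.4 the right-hand side is at most $2n^2\mu/\gamma$.

Apply Markov's inequality and a union bound over the at most $2n^\theta$ nodes. With probability at least $1-\varepsilon$, the conclusions of Lemma 4.1 hold at all internal nodes, and every chart satisfies

$$
\|WY\|\le8n^{\theta+2}\mu/(\gamma\varepsilon).
$$

Assume this event. Suppose that at an internal node we have $x\in Q_1$ and $\|v\|\le1$ with $\|F(x)v\|\le e$. By Lemma 4.1(iii) and Cauchy's estimate, some chart and some $t\in Q_1$ satisfy $\|F_\Phi(t)v\|\le e+C\mu$. Theorem 3.2 gives
$$\|Wv\|\le G(\mu+e),\qquad G=(2n/\varepsilon)^C/\gamma.$$
In the corresponding child, the vector $V^Tv$ has residual

$$
\|V^TF_\Phi(t)V\,V^Tv\|\le\|F_\Phi(t)v\|+\|Wv\|\le2G(\mu+e).
$$

Start at the root with $e=0$ and descend to a leaf. At each step, $\mu+e$ grows by a factor of at most $3G$. The projection errors therefore add up to at most $(6G)^{\log_2n}\mu$, which is at most $\varepsilon$ by the choice of $L$. ∎

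## 5. Solutions of the Optimization Problems

### 5.1. Regularization

A small random diagonal perturbation provides the eigenvalue condition in (3.1). We use the generalized Minami estimate [11, Corollary 2.4]. *Add to a fixed symmetric $n\times n$ matrix a diagonal matrix whose entries are independent, with densities at most $\varrho$. Then the probability of finding at least $j$ eigenvalues in a given interval of length $l$ is at most $(\varrho ln)^j/j!$.*

**Lemma 5.1 (Few Small Eigenvalues).** *Let $A(x)$ be a real symmetric $n\times n$ matrix function on a fixed box in $\mathbb R^d$, with Lipschitz constant at most $C$. Let $\Xi$ be diagonal, with independent entries uniform on $[-1,1]$, and let $0<\varepsilon<1$. There is a constant $C'$ such that, with probability at least $1-\varepsilon$, for every $x$ in the box the matrix $A(x)+\varepsilon\Xi$ has at most $d$ eigenvalues of modulus at most $\sigma=(\varepsilon/n)^{d+2}/C'$.*

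*Proof.* Take a net of $C\sigma^{-d}$ points such that every $A(x)$ is within $\sigma$ of the value at a net point. If the conclusion fails, then at some net point there are $d+1$ eigenvalues in $[-2\sigma,2\sigma]$. This has probability at most $C\sigma^{-d}(2\sigma n/\varepsilon)^{d+1}$, which is at most $\varepsilon$ for large $C'$. ∎

### 5.2. Quadratic Programs

The reduced problems are solved by Bienstock's algorithm [6, Theorem 1.3]. *Consider a rational quadratic program with a fixed number of quadratic inequality constraints, one of them strictly convex, and a tolerance $\epsilon\in(0,1)$. In time polynomial in the input length and $\log(1/\epsilon)$, the algorithm either proves infeasibility or returns a point with two properties: it violates each constraint by at most $\epsilon$, and its objective value exceeds that of any feasible point by at most $\epsilon$.*

**Theorem 5.2 (Global Solution).** *Fix $m\ge1$ and $\theta>\max\{\omega,m\}$. There is a randomized algorithm which, given (1.1) and $\varepsilon\in(0,1/2)$, uses $O(n^\theta\log^C(2n/\varepsilon))$ operations and either returns a vector or reports infeasibility. A returned vector always satisfies $q_i(w)\le\varepsilon$ for $i=1,\dots,m$. If (1.1) is feasible, then with probability at least $1-\varepsilon$ the algorithm returns an $\varepsilon$-solution.*

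*In particular, the CDT problem can be solved with any exponent $\theta>\omega$.*

*Proof.* Let $\varepsilon_0=\varepsilon/C$ for a large constant $C$. Draw independent $\Xi_0,\dots,\Xi_m$ as in Lemma 5.1, and put $\widetilde q_i(w)=q_i(w)+\varepsilon_0w^T\Xi_iw$. Let $\widetilde A_i$ be the matrix of $\widetilde q_i$, and let $M(\lambda)$ consist of the first $n$ rows of $\sum_{i=0}^m\lambda_i\widetilde A_i$.

**The subspaces.** For each $i=0,\dots,m$, set $\lambda_i=1$ and regard the other multipliers as $d=m$ parameters. Condition on the matrices $\Xi_l$ with $l\ne i$, and apply Lemma 5.1 on $Q_R$ to the leading $n\times n$ block of $M$.

The square of this block is a principal submatrix of $M^TM$. By interlacing, $F=M^TM/C$ satisfies (3.1) with $\nu=m+1$ and $\log(1/\gamma)=O(\log(2n/\varepsilon))$. Run Algorithm 2 on $F$ with tolerance $\varepsilon_0$, carrying along $A_0,\dots,A_m$ and the last unit vector $e_{n+1}$. All $m+1$ runs succeed with probability at least $1-2(m+1)\varepsilon_0\ge1-\varepsilon$.

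**One subspace contains a good point.** Suppose that (1.1) is feasible and that the runs succeed. The set $\{\widetilde q_1\le\varepsilon_0,\dots,\widetilde q_m\le\varepsilon_0\}$ is compact, contains the feasible set of (1.1), and lies in $\{\|w\|^2\le2\}$. Let $w_*$ minimize $\widetilde q_0$ over it. Then

$$
q_0(w_*)\le q_*+3\varepsilon_0,\qquad q_i(w_*)\le3\varepsilon_0\quad(i\ge1).
$$

The gradients of $\widetilde q_0,\dots,\widetilde q_m$ at $w_*$ are linearly dependent. Otherwise, the implicit function theorem would let us decrease $\widetilde q_0$ while keeping the other functions fixed. Thus $y_*=(w_*^T,1)^T$ satisfies $M(\lambda)y_*=0$ for some $\lambda\ne0$.

Divide $\lambda$ by an entry of largest modulus. Then $y_*$ is one of the null vectors covered by the corresponding run, so some leaf subspace contains a vector within $2\varepsilon_0$ of $y_*$. Dividing that vector by its last entry gives a vector $(w'^T,1)^T$ in the subspace with

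$$
q_0(w')\le q_*+\varepsilon_1,\qquad q_i(w')\le\varepsilon_1\quad(i\ge1),
$$

where $\varepsilon_1=\varepsilon/4$, provided that $\varepsilon_0/\varepsilon$ is small enough.

**The reduced problems.** For a leaf with basis $U$, let $e=U^Te_{n+1}$. Discard the leaf if $\|e\|<1/2$. In that case, all its vectors with last entry $1$ have norm greater than $2$, so it is not the leaf just found.

Otherwise, the vectors of the subspace with last entry $1$ are $U(z_0+Bz)$. Here $z_0=e/\|e\|^2$, and the columns of $B$ are an orthonormal basis of $e^\perp$. In the variable $z$, the functions $q_i$ have bounded coefficients, which are available from the compressed data. Moreover, $q_1=\|z\|^2+\|z_0\|^2-2$.

Round the coefficients to $O(\log(2n/\varepsilon))$ bits, so that each function changes by at most $\varepsilon_1$ on $\|z\|\le2$. For $q_1$, round only the constant term. Apply Bienstock's algorithm with tolerance $\varepsilon_1$ to the rounded functions $\widehat q_i$, under the constraints $\widehat q_i\le2\varepsilon_1$.

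Any output has $q_1\le4\varepsilon_1$, hence $\|z\|\le2$, and hence $q_i\le4\varepsilon_1=\varepsilon$ for all $i\ge1$. In the leaf found above, $w'$ is feasible for the rounded problem. That leaf therefore yields an output with
$$q_0\le q_0(w')+3\varepsilon_1\le q_*+\varepsilon.$$

Return the output with the least value of $q_0$, lifted to $\mathbb R^n$. If there is no output, report infeasibility. Each of the $O(n^\theta)$ reduced problems has polylogarithmic size, so the cost bound follows from Theorem 4.5. ∎

**Remark 5.3.** The proof never uses the signs of the multipliers. An equality constraint therefore counts as only one of the $m$ constraints. One replaces $q_i$ by $|q_i|$ in the estimates and passes two inequalities to the reduced solver.

**Remark 5.4.** For the CDT problem, exact feasibility is recovered from a known point $w^\circ$ with $q_1(w^\circ),q_2(w^\circ)\le-\sigma<0$. If $\varepsilon\le\sigma$, convexity shows that $(1-\varepsilon/\sigma)w+(\varepsilon/\sigma)w^\circ$ is feasible. Its objective value is $q_*+O(\varepsilon/\sigma)$.

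### 5.3. Eigenvalue Minimization

The cover also treats minimization of a smallest eigenvalue, the direction opposite to that of [20].

**Theorem 5.5 (Global Eigenvalue Minimization).** *Let $A(x)$ be a real symmetric $n\times n$ matrix polynomial of fixed degree in $d$ variables, with coefficients of norm at most $1$. Let $\theta>\max\{\omega,d\}$ and $\varepsilon\in(0,1/2)$. In $O(n^\theta\log^C(2n/\varepsilon))$ operations one can find, with probability at least $1-\varepsilon$, a point of $Q_1$ at which $\lambda_{\min}(A(x))$ is within $\varepsilon$ of its minimum over $Q_1$.*

*Proof.* Put $\varepsilon_0=\varepsilon^2/C$ and $\widetilde A=A+\varepsilon_0\Xi$. Apply Lemma 5.1 to $A(x)-\lambda I$ in the $d+1$ variables $(x,\lambda)$. It shows that $(\widetilde A-\lambda I)^2/C$ satisfies (3.1) for all levels $\lambda$ in a fixed interval containing the relevant spectra.

For a given level $\lambda$, compute the subspace cover with tolerance $\varepsilon_0$ and make two kinds of test. First, test whether $\widetilde A(0)-\lambda I$ fails to be positive definite. Second, for each leaf, test whether $U^T\widetilde A(x)U$ has an eigenvalue at most $\lambda+C\varepsilon_0$ for some $x\in Q_1$. Through the characteristic polynomial, the latter is a real algebraic problem in $d+1$ variables of polylogarithmic degree, so it has polylogarithmic cost [4].

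If a test succeeds, it provides a point with $\lambda_{\min}(\widetilde A(x))\le\lambda+C\varepsilon_0$, by monotonicity. If none succeeds, the minimum exceeds $\lambda$. For otherwise, continuity would give a null vector of $\widetilde A(x)-\lambda I$ at some $x\in Q_1$, and the leaf near that vector would pass its test.

Bisection on $\lambda$ finishes after $O(\log(1/\varepsilon_0))$ steps. The total failure probability is $O(\varepsilon_0\log(1/\varepsilon_0))$, which is at most $\varepsilon$. ∎

## 6. Concluding Remarks

We have shown that the CDT problem can be solved globally and to high accuracy with any exponent above that of matrix multiplication. With $m\ge3$ constraints, any exponent above $m$ is attainable. Both results come from applying monotonicity and interpolation to a tree of subspaces that covers every null vector of a parameter-dependent matrix.

The bounds count arithmetic operations, as does the $O(n^6)$ bound of [25]. We have not proved a corresponding bit complexity bound. The powers of the logarithm are large, and we make no claim about practical speed.

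We also do not know whether the exponent $m$ is optimal for $m\ge3$. The framework covers all real KKT points and ignores second-order optimality conditions. Using those conditions to discard charts might lower the exponent further.
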